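\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}

\title[Entropy Decay to Non-Equilibrium Steady States]{Entropy Decay and Hypercontractivity for Degenerate Fokker-Planck Equations with Non-Equilibrium Steady States}
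\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove exponential decay of relative entropy and hypercontractivity for networks of anharmonic oscillators coupled to heat baths at arbitrary temperatures, including Fermi-Pasta-Ulam-Tsingou chains of any length. No smallness is assumed. The steady state, which is not explicit, lies between the Gibbs states of the coldest and the hottest bath up to polynomial factors. These results follow from necessary and sufficient conditions for entropy decay and for hypercontractivity in a general class of degenerate Fokker-Planck equations with nonlinear drift.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
In a degenerate Fokker-Planck equation the noise acts in a few directions only, and the drift has to carry its effect to the others. For a linear drift,
\begin{equation}\label{eq:linear}
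\partial_t f=\dv(\D\nabla f+\C xf),
\end{equation}
the trend to equilibrium is understood in detail. Arnold and Erb \cite{AE} proved that all admissible relative entropies decay exponentially. Arnold, Einav and W\"ohrer \cite{AEW} combined spectral theory with hypercontractivity to obtain the sharp rate $(1+t^{2n})e^{-2\mu t}$ for the $p$-entropies, where $\mu$ and $n$ are read off the Jordan form of $\C$; see also Monmarch\'e \cite{Mo}. For nonlinear drifts much is known when the steady state is an explicit Gibbs measure. We mention Villani's memoir \cite{Vi} and the recent work of Lu \cite{Lu} and of Li and Lu \cite{LL1,LL2} on Langevin dynamics with convex or semiconvex potentials.

Far less is known out of equilibrium. The standard example is a chain of anharmonic oscillators whose ends touch heat baths at different temperatures. Existence and uniqueness of a steady state, and exponential convergence in weighted total variation, were established in the series of works \cite{EPR,RT,Ca,CEHR}. The steady state is not explicit, however, and these works give no decay estimate for entropies relative to it. Villani \cite[\S9.2]{Vi} asked for a hypocoercivity theory of such chains and pointed to the missing information on the steady state as the obstacle. The non-equilibrium entropy estimates that we know of require a drift that contracts distances, at least at infinity \cite{Wa,Mo,MW}, or a small perturbation of a harmonic chain (Menegaki \cite{Me}).

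In this paper we extend the results of \cite{AE,AEW} to such systems, with no restriction on the size of the anharmonicity or of the temperature differences.

\subsection{The Setting and the Main Results}
We consider
\begin{equation}\label{eq:FP}
\partial_t f=\dv\big(\D\nabla f+(\G\nabla H-B)f\big),\qquad t>0,\ x\in\R^d,
\end{equation}
with constant \emph{diffusion} and \emph{friction} matrices $\D$ and $\G$, an \emph{energy} $H$ and a vector field $B$. The solution $f(t)$ with datum $f_0$ is the law of the process
$$dx_t=(B-\G\nabla H)(x_t)\,dt+\sqrt{2\D}\,dw_t$$
started from $f_0$. Its semigroup is $P_t$ and its generator is
$$\cL=\tr(\D\nabla^2)+(B-\G\nabla H)\cdot\nabla.$$
A \emph{steady state} $f_\infty$ is the density of an invariant probability measure $\pi$. Replacing $B$ by $-B$ gives the \emph{reversed equation}, whose objects carry a superscript~$-$.

Call a smooth function \emph{tempered} if each of its derivatives grows at most polynomially, and let $X_1,\dots,X_d$ be the constant vector fields given by the columns of $\D^{1/2}$. Our conditions are:
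\begin{enumerate}
\item[(A)] $\D$ and $\G$ are symmetric, positive semidefinite, and $T_-\G\le\D\le T_+\G$ with $0<T_-\le T_+$. Both $H$ and $B$ are tempered, $H\ge\max(1,c|x|^a)$ for some $a,c>0$, the matrix $\G(\nabla^2H)\G$ is bounded, $\dv B=0$ and $B\cdot\nabla H=0$.
\item[(B)] There are $t_0,C>0$ and $0<\kappa<1$ such that $P_{t_0}H\le\kappa H+C$ and $P^-_{t_0}H\le\kappa H+C$.
\item[(C)] Each $\partial_{x_i}$ is a finite combination, with tempered coefficients, of fields obtained from $X_1,\dots,X_d$ by repeated brackets with $B,X_1,\dots,X_d$.
\end{enumerate}
Their roles are as follows.
\begin{itemize}
\item Condition (A) describes a conservative system in contact with baths whose temperatures lie in $[T_-,T_+]$. Unless $\D$ is a multiple of $\G$, there is in general no formula for $f_\infty$.
\item Condition (B) says that a fixed fraction of a large energy is lost, on average, in a fixed time. We will also meet the stronger condition
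\begin{equation}\tag{B$'$}\label{eq:Bprime}
P_{t_0}e^{\theta H}\le Ce^{\kappa\theta H}\quad\text{for some }t_0,\theta,C>0\text{ and }0<\kappa<1.
\end{equation}
\item Condition (C) is H\"ormander's condition with polynomial bounds.
\end{itemize}
In the normalised coordinates of \cite{AEW}, where $\C+\C^T=2\D$, equation \eqref{eq:linear} is the case $H=1+|x|^2/2$, $\G=\D$, $B=(\D-\C)x$. Condition (B) then says that $\C$ is positively stable.

\begin{definition}[\cite{AMTU}]
A function $\psi\in C([0,\infty))\cap C^4((0,\infty))$ is \emph{admissible} if $\psi(1)=\psi'(1)=0$, $\psi''>0$ and $1/\psi''$ is concave. For a probability density $f$ we set
$$e_\psi(f|f_\infty)=\int\psi(f/f_\infty)f_\infty\,dx.$$
We write $e_1$ for the Boltzmann entropy, given by $\psi_1(y)=y\log y-y+1$, and $e_p$, $1<p\le2$, for the entropy given by $\psi_p(y)=\frac{y^p-p(y-1)-1}{p(p-1)}$.
\end{definition}

Our main example is a \emph{network of oscillators} on a finite connected graph with sites $1,\dots,N$. Here $x=(q,p)\in\R^{2N}$,
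$$H=1+\tfrac12|p|^2+\Phi(q),\qquad \Phi(q)=\sum_iU_i(q_i)+\sum_{\text{edges }ij}V_{ij}(q_i-q_j),$$
and
\begin{equation}\label{eq:network}
dq_i=p_i\,dt,\qquad dp_i=-\partial_i\Phi\,dt-\gamma_ip_i\,dt+\sqrt{2\gamma_iT_i}\,dw_i .
\end{equation}
The frictions $\gamma_i$ and temperatures $T_i$ are positive on a set $\cB$ of bath sites, and $\gamma_i=0$ elsewhere. We put $T_-=\min_\cB T_i$ and $T_+=\max_\cB T_i$. The potentials are non-negative and tempered, and we assume:
\begin{enumerate}
\item[(N1)] For some $\ell\ge2$, each $V_{ij}''(r)$ is bounded above and below by positive multiples of $|r|^{\ell-2}$ for large $|r|$. At no point do all derivatives of $V_{ij}$ of order at least two vanish.
\item[(N2)] Each $U_i$ is either zero or satisfies the first part of (N1) with an exponent $\ell_i\in[2,\ell]$. At least one $U_i$ is not zero.
\item[(N3)] Start from the set $\cB$ and, whenever a site of the current set has exactly one neighbour outside it, add that neighbour. This procedure reaches every site.
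\end{enumerate}
Condition (N3) is taken from \cite{CEHR}, and holds for a chain with baths at its ends. The Fermi-Pasta-Ulam-Tsingou chain, with any quartic interaction of positive leading coefficient, is covered both with fixed ends and with harmonic or quartic pinning. The potentials need not be convex.

Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \textup{(N1)--(N3)}. For all frictions and temperatures, the network \eqref{eq:network} has a unique steady state $f_\infty$, and there are $C,m,\lambda>0$ with the following properties.
\begin{enumerate}[(i)]
\item $C^{-1}H^{-m}e^{-H/T_-}\le f_\infty\le CH^me^{-H/T_+}$.
\item For every admissible $\psi$, every probability density $f_0$ and all $t\ge0$,
$$e_\psi(f(t)|f_\infty)\le Ce^{-\lambda t}e_\psi(f_0|f_\infty).$$
\item For all large $t$, $P_t$ is compact on $L^2(\pi)$ and $\norm{P_t}_{L^2(\pi)\to L^4(\pi)}=1$.
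\item Let $\mu$ be the infimum of $-\operatorname{Re}z$ over the non-zero eigenvalues $z$ of $\cL$ in $L^2(\pi)$, and let $n+1$ be the size of the largest Jordan block with $\operatorname{Re}z=-\mu$. Then $\mu>0$, and for $1<p\le2$
$$e_p(f(t)|f_\infty)\le C_p\big(e_p(f_0|f_\infty)+e_p(f_0|f_\infty)^{2/p}\big)(1+t^{2n})e^{-2\mu t}.$$
The dependence on $t$ is optimal. (If there is no non-zero eigenvalue, the bound holds with every finite $\mu$.)
\item If $\ell=2$, then $f_\infty$ satisfies the logarithmic Sobolev inequality
$$e_1(f|f_\infty)\le C\int|\nabla\log(f/f_\infty)|^2f\,dx.$$
\end{enumerate}
\end{theorem}

We deduce this from a characterisation that holds for the whole class \eqref{eq:FP}.

\begin{theorem}\label{thm:general}
Assume \textup{(A)} and \textup{(C)}.
\begin{enumerate}[(a)]
\item Condition \textup{(B)} holds if and only if both \eqref{eq:FP} and the reversed equation have a steady state for which
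\begin{equation}\label{eq:decay}
e_1(f(t)|f_\infty)\le Ce^{-\lambda t}e_1(f_0|f_\infty)\qquad\text{for all }f_0\text{ and }t\ge0,
\end{equation}
with some $C,\lambda>0$. In that case the steady state is unique, and the lower bound in \textup{(i)} and statement \textup{(ii)} of Theorem \ref{thm:main} hold.
\item Assume \textup{(B)}. Then \eqref{eq:Bprime} holds if and only if some $P_t$ is bounded from $L^2(\pi)$ to $L^4(\pi)$. In that case statements \textup{(i)--(iv)} of Theorem \ref{thm:main} hold, and so does the inequality in \textup{(v)} if $B-\G\nabla H$ is globally Lipschitz.
\end{enumerate}
\end{theorem}

The necessity in (a) shows that a restriction like (N2) cannot be avoided: entropy decay fails for the $\phi^4$ chain (Proposition \ref{prop:negative}).

The main new ingredient is the lower bound on $f_\infty$. It comes from the observation that $-\log f_\infty-H/T_-$ is, up to a bounded error, subharmonic for the \emph{reversed} process. Together with a crude upper bound on the transition density, it controls the ratio of that density to $f_\infty$ by a function of the energy alone. Decay of the energy can then be converted into decay of the entropy. No bound on the derivatives of $\log f_\infty$ is needed.

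\begin{remark}
To our knowledge, the lower bound in (i) and statements (ii)--(v) are new for strongly anharmonic chains out of equilibrium. Our constants are not explicit, and we say nothing about their dependence on $N$, which \cite{Me} tracks in the perturbative regime. We do not know whether (v) holds for $\ell>2$.
\end{remark}

The paper is organised as follows. In \S\ref{sec:FP} we collect basic properties of \eqref{eq:FP}, and in \S\ref{sec:steady} we study the steady state. Part (a) of Theorem \ref{thm:general} is proved in \S\ref{sec:entropy}, and part (b) in \S\ref{sec:hyper} and \S\ref{sec:fisher}. Networks are treated in \S\ref{sec:networks}.

\section{The Fokker-Planck Equation}\label{sec:FP}
Conditions (A) and (C) are in force from now on. They are unchanged under $B\mapsto-B$, so all results apply to the reversed equation too. The letters $c,C,m$ denote positive constants that may change from line to line. We write $|\xi|_\G^2=\xi\cdot\G\xi$, and likewise for $\D$. Since $\D$ and $\G$ have the same range, $\tr(\D\nabla^2H)$ and $\tr(\G\nabla^2H)$ are bounded, say by $C_0>0$.

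\begin{lemma}\label{lem:growth}
The process does not explode. Let $\cD_t=\int_0^t|\nabla H(x_s)|_\G^2ds$. For $0<\beta\le1/T_+$,
$$\exp\big(\beta H(x_t)+\beta(1-\beta T_+)\cD_t-\beta C_0t\big)$$
is a supermartingale. Moreover
\begin{equation}\label{eq:growth}
P_tH\le H+C_0t,\qquad P_te^{\beta H}\le e^{\beta(H+C_0t)}.
\end{equation}
\end{lemma}
\begin{proof}
We have $\cL H=\tr(\D\nabla^2H)-|\nabla H|_\G^2\le C_0$ and
$$\cL e^{\beta H}=\beta e^{\beta H}\big(\cL H+\beta|\nabla H|_\D^2\big)\le\beta e^{\beta H}\big(C_0-(1-\beta T_+)|\nabla H|_\G^2\big).$$
Apply It\^o's formula up to the exit times of the sublevel sets of $H$, and then Fatou's lemma.
\end{proof}

By H\"ormander's theorem \cite{Ho,IK}, the process has a transition density $\rho_t(x,y)$ that is smooth in $(t,x,y)$ for $t>0$, and steady states are smooth.

\begin{lemma}\label{lem:positive}
Every steady state is strictly positive. For every compact set $K$ and all large $t$, the measures $P_t(x,\cdot)$, $x\in K$, dominate a common non-zero measure.
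\end{lemma}
\begin{proof}
The flow of $B$ preserves volume and the compact sets $\{H\le E\}$, so almost every point is recurrent. A control system $\dot x=\pm B+\sum_ju_jX_j$ with recurrent drift and a bracket generating family of fields is controllable \cite[Chapter 8]{AS}. The field $\G\nabla H$ takes values in the span of the $X_j$ and can be absorbed in the control. By the support theorem \cite{SV}, a diffusion with matrix $\D$ and drift $\pm B\pm\G\nabla H$ therefore reaches every open set, from every point, with positive probability.

A steady state solves
\begin{equation}\label{eq:stationary}
\tr(\D\nabla^2f_\infty)+(\G\nabla H-B)\cdot\nabla f_\infty+\tr(\G\nabla^2H)f_\infty=0.
\end{equation}
Along the diffusion with drift $\G\nabla H-B$, the product of $f_\infty$ with a positive Feynman-Kac factor is thus a non-negative local martingale. If $f_\infty$ vanished at one point, it would vanish on a dense set, which is impossible.

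For the second claim, choose an open interval $I$ and open sets $O_1,O_2$ with $\rho_t(x,y)\ge c$ on $I\times O_1\times O_2$. After shrinking $O_2$, there is $s>0$ with $\inf_{O_2}P_s(\cdot,O_1)>0$. Hence $\inf_{O_1}P_t(\cdot,O_1)>0$ for $t\in I+s$, and by iteration for all large $t$. Cover $K$ by finitely many open sets, on each of which some $P_{s_i}(\cdot,O_1)$ is bounded below. For large $t$ it follows that $P_t(x,\cdot)$ dominates, uniformly in $x\in K$, a multiple of Lebesgue measure on $O_2$.
\end{proof}

We also need H\"ormander's theorem with constants that are polynomial in the energy. The proof is Kohn's \cite{Ko}; polynomial weights were tracked in a similar way by Eckmann and Hairer \cite{EH}.

\begin{prop}\label{prop:hypo}
Every smooth solution of \eqref{eq:FP} on $(0,2)\times\R^d$ satisfies
$$|f(1,y)|\le CH(y)^m\int_0^2\int_{\{|H-H(y)|<2\}}|f(t,x)|\,dx\,dt .$$
In particular,
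\begin{equation}\label{eq:kernel}
\rho_t(x,y)\le CH(y)^m\qquad\text{for all }x,y\in\R^d\text{ and }t\ge1.
\end{equation}
\end{prop}
\begin{proof}
Put $E=H(y)$, and let $\lesssim$ denote inequality up to a factor $CE^m$. A \emph{cut-off} is a function $\chi_1(t)\chi_2(H-E)$, with $\chi_1\in C_c^\infty(0,2)$ and $\chi_2\in C_c^\infty(-2,2)$ independent of $E$. Fix $\zeta\in C_c^\infty(\R)$ equal to $1$ on $[-3,3]$, and multiply the variable coefficients of \eqref{eq:FP} by $\zeta(H-E)$. Near the support of any cut-off we then have $\cP f=0$, where
$$\cP=X_0-\sum_{j\ge1}X_j^2+\sum_{j\ge1}a_jX_j+a_0,\qquad X_0=\partial_t+\zeta(H-E)B\cdot\nabla .$$
The fields $X_0,\dots,X_d$ are skew-symmetric in $L^2(\R^{1+d})$. Each derivative of a coefficient or of a cut-off is $\lesssim1$.

Let $\Lambda=(1-\Delta_{t,x})^{1/2}$ and $\norm{u}_s=\norm{\Lambda^su}_{L^2}$. An operator \emph{of order $r$} will be a pseudodifferential operator each of whose $S^r_{1,0}$ symbol seminorms is $\lesssim1$. In the standard calculus, seminorms of products, adjoints and commutators, and Sobolev operator norms, are bounded by polynomials in finitely many seminorms. So the usual rules hold with $\lesssim$.

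\emph{Step 1.} For a Schwartz function $u$ put $Q=\norm{\cP u}_0+\norm{u}_0$. Integration by parts gives
\begin{equation}\label{eq:K1}
\sum_{j\ge1}\norm{X_ju}_0^2\lesssim|\ip{\cP u,u}|+\norm{u}_0^2\lesssim Q^2 .
\end{equation}
If $S$ has order $r$, then $[X_j^2,S]=2[X_j,S]X_j+[X_j,[X_j,S]]$, and so
\begin{equation}\label{eq:K2}
[\cP,S]=\sum_{j\ge1}S_jX_j+S_0\quad\text{with }S_0,\dots,S_d\text{ of order }r.
\end{equation}
Thus $\norm{\cP Su}_{-r}\lesssim Q$. For $r\ge0$, \eqref{eq:K1} applied to $Su$ gives $\norm{X_jSu}_0\lesssim Q+\norm{Su}_r$ for $j\ge1$. Expressing $X_0$ through $\cP$ and integrating by parts once, we obtain
\begin{equation}\label{eq:K3}
|\ip{X_ju,Su}|\lesssim Q\,(Q+\norm{Su}_r),\qquad 0\le j\le d .
\end{equation}
The choice $S=\Lambda^{-1}X_0$ gives $\norm{X_0u}_{-1/2}\lesssim Q$.

\emph{Step 2.} Suppose a vector field $Y$ of order $1$ satisfies $\norm{Yu}_{\epsilon-1}\lesssim Q$, with $0<\epsilon\le1$. Let $Z=[X_j,Y]$ with $0\le j\le d$, $\delta=\epsilon/4$, and $S=\Lambda^{2\delta-2}Z$, which has order $2\delta-1$. Then
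$$\norm{Zu}_{\delta-1}^2=\ip{Zu,Su}=-\ip{S^*Yu,X_ju}-\ip{X_ju,Y^*Su}-\ip{Yu,[X_j,S]u}.$$
The last term is $\lesssim\norm{Yu}_{2\delta-1}\norm{u}_0\lesssim Q^2$. Both $S^*Y$ and $Y^*S$ have the form $S'Y+S''$ with $S',S''$ of order $2\delta-1$. They have order $2\delta$, and
$$\norm{(S'Y+S'')u}_{2\delta}\lesssim\norm{Yu}_{\epsilon-1}+\norm{u}_0\lesssim Q.$$
By \eqref{eq:K3}, $\norm{Zu}_{\delta-1}\lesssim Q$. Using (C) and the bound on $X_0u$, we find $\epsilon\in(0,\frac12]$ such that for every cut-off $\chi$
\begin{equation}\label{eq:K4}
\norm{\chi u}_\epsilon\lesssim Q .
\end{equation}

\emph{Step 3.} Put $N_s(\chi)=\norm{\chi f}_s+\sum_{j\ge1}\norm{X_j(\chi f)}_s$. Let $\chi'$ be a cut-off equal to $1$ near the support of $\chi$. Since $\chi\cP(\chi'f)=0$, \eqref{eq:K2} with $S=\Lambda^r\chi$ gives
$$\norm{\cP\Lambda^r\chi f}_{s-r}\lesssim N_s(\chi').$$
Take $r=s$ and apply \eqref{eq:K4} to $u=\Lambda^s\chi f=\chi'u+[\Lambda^s,\chi']\chi f$. This gives $\norm{\chi f}_{s+\epsilon}\lesssim N_s(\chi')$. Next take $r=s+\epsilon/2$ and apply the first inequality of \eqref{eq:K1} to $\Lambda^r\chi f$. This gives $N_{s+\epsilon/2}(\chi)\lesssim N_s(\chi')$.

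For $s=-d-2$ we have $N_s(\chi)\le C\norm{\chi f}_{L^1}$. Finitely many steps and the Sobolev embedding prove the first claim. For \eqref{eq:kernel}, apply it to $s\mapsto\rho_{t-1+s}(x,\cdot)$.
\end{proof}

\section{The Study of the Steady State}\label{sec:steady}
We begin with the tails of $\pi$.

\begin{lemma}\label{lem:tails}
Suppose that $\norm{\nu P_t-\pi}_{TV}\le Ce^{-ct}$ for one compactly supported probability measure $\nu$. Then $\int e^{\theta H}d\pi<\infty$ for some $\theta>0$.
\end{lemma}
\begin{proof}
By \eqref{eq:growth}, $\pi(H\ge E)\le Ce^{-(E-C_0t)/T_+}+Ce^{-ct}$. Take $t=E/(2C_0)$.
\end{proof}

The next proposition is the key to the paper. It is a logarithmic transformation in the spirit of Fleming \cite{Fl}, and can be viewed as a one-sided form of McLennan's representation of steady states by dissipated heat \cite{MN}.

\begin{prop}\label{prop:reversal}
Let $f_\infty$ be a steady state of \eqref{eq:FP} and $K$ a compact set. Let $\tau$ be a finite stopping time of the reversed process with $x_\tau^-\in K$. Then
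$$-\log f_\infty(x)\le\frac{H(x)}{T_-}+\max_K(-\log f_\infty)+C_1\E_x^-\tau,\qquad C_1=C_0\Big(1+\frac1{T_-}\Big).$$
\end{prop}
\begin{proof}
By \eqref{eq:stationary}, $\cL^-f_\infty=-2\G\nabla H\cdot\nabla f_\infty-\tr(\G\nabla^2H)f_\infty$. For $\varphi=-\log(f_\infty+\epsilon)$, $\epsilon>0$, this gives
\begin{align*}
\cL^-\varphi&=|\nabla\varphi|_\D^2-2\G\nabla H\cdot\nabla\varphi+\frac{f_\infty}{f_\infty+\epsilon}\tr(\G\nabla^2H)\\
&\ge T_-|\nabla\varphi|_\G^2-2\G\nabla H\cdot\nabla\varphi-C_0\ \ge\ -\frac{|\nabla H|_\G^2}{T_-}-C_0 .
\end{align*}
Since $\cL^-H\le C_0-|\nabla H|_\G^2$, the function $F=\varphi-H/T_-$ satisfies $\cL^-F\ge-C_1$. Let $\tau_j$ be the minimum of $j$ and the exit time from $\{H<j\}$. Dynkin's formula gives
$$F(x)\le\E_x^-F(x^-_{\tau\wedge\tau_j})+C_1\E_x^-\tau .$$
As $F\le-\log\epsilon$, Fatou's lemma allows us to let $j\to\infty$. Finally $F\le\max_K(-\log f_\infty)$ on $K$, and we let $\epsilon\to0$.
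\end{proof}

From now on $\norm{\cdot}_r$ is the norm of $L^r(\pi)$, $\Pi u=\int u\,d\pi$, and $P_t^*$ is the adjoint of $P_t$ in $L^2(\pi)$. With $k_t(x,y)=\rho_t(x,y)/f_\infty(y)$ we have
$$P_t^*g(y)=\int g(x)k_t(x,y)\,d\pi(x),\qquad \frac{f(t)}{f_\infty}=P_t^*\frac{f_0}{f_\infty}.$$

\begin{theorem}\label{thm:steady}
Assume \textup{(B)}. There is a unique steady state, $\int e^{\theta H}d\pi<\infty$ for some $\theta>0$, and $f_\infty\ge cH^{-m}e^{-H/T_-}$. Moreover, with $M=1+1/T_-$,
\begin{align}
P_tH&\le Ce^{-ct}H+C,\label{eq:energy}\\
\norm{P_t^*g}_1&\le Ce^{-ct}\int H^{1/2}|g|\,d\pi\qquad\text{if }\Pi g=0,\label{eq:harris}\\
k_t(x,y)&\le Ce^{MH(y)}\qquad\text{for }t\ge1.\label{eq:ratio}
\end{align}
\end{theorem}
\begin{proof}
Iterating (B) and using \eqref{eq:growth} gives \eqref{eq:energy}. By Jensen's inequality, $P_tH^{1/2}\le\frac12H^{1/2}+C$ for all large $t$, with $C$ independent of $t$. Lemma \ref{lem:positive} provides the minorisation on sublevel sets required by Harris' theorem \cite{HM11}. That theorem yields a unique invariant probability measure $\pi$ and the bound $\norm{P_t(x,\cdot)-\pi}_{TV}\le Ce^{-ct}H(x)^{1/2}$. This implies \eqref{eq:harris}, and Lemma \ref{lem:tails} gives $\theta$.

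By (B), there are $\kappa'<1$ and a compact sublevel set $K$ of $H$ such that $P_{t_0}^-H\le\kappa'H$ outside $K$. Let $\tau$ be the first multiple of $t_0$ at which the reversed process is in $K$. Since $H\ge1$, the event $\{\tau>jt_0\}$ has probability at most $(\kappa')^jH(x)$. Hence $\E_x^-\tau\le C(1+\log H(x))$. Proposition \ref{prop:reversal} and Lemma \ref{lem:positive} give the lower bound on $f_\infty$, and \eqref{eq:kernel} then gives \eqref{eq:ratio}.
\end{proof}

\section{Rates of Convergence for Admissible Entropies}\label{sec:entropy}
It suffices to consider the Boltzmann entropy, by the following lemma.

\begin{lemma}\label{lem:admissible}
Fix $t$, and suppose that $e_1(f(t)|f_\infty)\le r\,e_1(f_0|f_\infty)$ for all $f_0$. Then $e_\psi(f(t)|f_\infty)\le4r\,e_\psi(f_0|f_\infty)$ for all admissible $\psi$ and all $f_0$.
\end{lemma}
\begin{proof}
For $b\ge0$ let $\psi^{b}(y)=(1+b)\psi_1\big(\frac{y+b}{1+b}\big)$, so that $(\psi^b)''=1/(y+b)$. Applying the hypothesis to $(f_0+bf_\infty)/(1+b)$ shows that it holds for $\psi^b$ in place of $\psi_1$. It also holds for $\psi_2$, because $b\psi^b$ increases to $\psi_2$ as $b\to\infty$. It therefore holds for all positive mixtures of these functions.

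Let $\psi$ be admissible. As $1/\psi''$ is positive and concave, $\omega(y)=y\psi''(y)$ is non-decreasing and $\omega(y)/y$ is non-increasing. So the least concave majorant $\tilde\omega$ of $\omega$ satisfies $\omega\le\tilde\omega\le2\omega$. Write
$$\tilde\omega(y)=\alpha+\beta y+\int\min(y,b)\,d\sigma(b),\qquad\alpha,\beta,\sigma\ge0,$$
and put $\tilde\psi=\alpha\psi_1+\beta\psi_2+\int b\psi^b\,d\sigma(b)$. Since $\frac{yb}{y+b}\le\min(y,b)\le\frac{2yb}{y+b}$, we have $\frac12\tilde\psi''\le\psi''\le2\tilde\psi''$. Hence $\frac12\tilde\psi\le\psi\le2\tilde\psi$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(a), sufficiency of \textup{(B)}]
In view of Theorem \ref{thm:steady} and Lemma \ref{lem:admissible}, it remains to prove \eqref{eq:decay}. Let
$$g=\frac{f_0}{f_\infty}-1,\qquad\Psi(s)=s\log(1+s),\qquad J(g)=\int\Psi(|g|)\,d\pi.$$
The function $\Psi$ is convex, $\Psi(2s)\le4\Psi(s)$, and $J(g)$ is comparable to $e_1(f_0|f_\infty)$ with absolute constants. We may assume that $J(g)<\infty$. For $0<\eta\le1$ and $s,z\ge0$ we have
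\begin{equation}\label{eq:young}
s\log(1+z)\le\eta\Psi(s)+C_\eta\big(z^2+z^{1+1/\eta}\big).
\end{equation}
Indeed, either $\log(1+z)\le\eta\log(1+s)$, or $s<(1+z)^{1/\eta}-1$.

Fix $\eta$, and choose $\epsilon>0$ with $(1+1/\eta)M\epsilon\le\theta$, where $\theta$ and $M$ are as in Theorem \ref{thm:steady}. Let
$$A=\{(x,y):H(y)\le\epsilon H(x)+R\}.$$
By \eqref{eq:energy} and Markov's inequality, we can fix $R$, depending on $\eta$, such that for all large $t$
\begin{equation}\label{eq:bad}
\sup_x\int\mathbf 1_{A^c}(x,y)\rho_t(x,y)\,dy\le\eta .
\end{equation}
Put $h=|P_t^*g|$. Then $h\le h_1+h_2$, where
$$h_1(y)=\int\mathbf 1_A|g(x)|k_t(x,y)\,d\pi(x),\qquad h_2(y)=\int\mathbf 1_{A^c}|g(x)|k_t(x,y)\,d\pi(x).$$
At each point $h\le2h_2$ or $h\le2h_1$, so
$$\Psi(h)\le4\Psi(h_2)+2h_1\log(1+h).$$
Since $\int k_t(x,y)\,d\pi(x)=1$, Jensen's inequality and \eqref{eq:bad} give $\int\Psi(h_2)\,d\pi\le\eta J(g)$.

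For the other term, let $\delta=\norm{P_{t-1}^*g}_1\le2$. By \eqref{eq:ratio}, $h\le C\delta e^{MH}$. The definition of $A$, \eqref{eq:young} and the choice of $\epsilon$ give
$$\int h_1\log(1+h)\,d\pi\le\int|g|\log\big(1+C\delta e^{MR}e^{M\epsilon H}\big)\,d\pi\le\eta J(g)+C_\eta'\delta^2,$$
with $C'_\eta$ independent of $t$. Because $e^{\theta H}\in L^1(\pi)$, the weighted Pinsker inequality of Bolley and Villani \cite{BV} states that $(\int H^{1/2}|g|\,d\pi)^2\le Ce_1(f_0|f_\infty)$. With \eqref{eq:harris} this yields $\delta^2\le Ce^{-2ct}J(g)$. Altogether,
$$J(P_t^*g)\le\big(6\eta+C_\eta''e^{-2ct}\big)J(g).$$
Choosing first $\eta$ small and then $t$ large, we get $e_1(f(t)|f_\infty)\le\frac12e_1(f_0|f_\infty)$ for all $f_0$. The entropy is non-increasing in time, so \eqref{eq:decay} follows. The same proof applies to the reversed equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(a), necessity of \textup{(B)}]
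Let $f_\infty^+$ and $f_\infty^-$ be steady states of the two equations that satisfy \eqref{eq:decay}. They are smooth and positive. Write $e^\pm(\nu)=e_1(\nu|f_\infty^\pm)$. Pinsker's inequality and Lemma \ref{lem:tails} give $\int e^{\theta H}d\pi^\pm<\infty$ for some $\theta>0$. Lemma \ref{lem:admissible} with $\psi=\psi_2$, applied to bounded perturbations of $f_\infty^\pm$, gives $\norm{P_t^\pm-\Pi^\pm}_{2\to2}\le Ce^{-\lambda t/2}$.

\emph{Return times.} For a large compact set $K$ and a large $t_1$,
$$\norm{\mathbf 1_{K^c}P^-_{t_1}\mathbf 1_{K^c}}_{2\to2}\le\pi^-(K^c)+Ce^{-\lambda t_1/2}\le\tfrac12.$$
So the first multiple $\tau$ of $t_1$ at which the reversed process is in $K$ has an exponential moment when the initial law is $\pi^-$. We use the entropy inequality
\begin{equation}\label{eq:DV}
\int F\,d\nu\le e_1(\nu|f_\infty)+\log\int e^F\,d\pi
\end{equation}
with $F(x)=c\,\E_x^-\tau$. It gives $\E_\nu^-\tau\le C+Ce^-(\nu)$ for every probability density $\nu$. Now let the process run for a time $s$ before starting the clock. By \eqref{eq:decay}, the resulting stopping time $\tau_s$ satisfies
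$$x^-_{\tau_s}\in K,\qquad\E_\nu^-\tau_s\le s+C+Ce^{-\lambda s}e^-(\nu).$$

\emph{Entropy and energy.} Let $\nu$ be bounded and compactly supported, so that $e^\pm(\nu)<\infty$. Integrate Proposition \ref{prop:reversal}, with $\tau_s$ and a large fixed $s$, against $\nu$. We obtain
$$e^+(\nu)\le\int\nu\log\nu\,dx+\frac1{T_-}\int H\nu\,dx+C+\frac12e^-(\nu).$$
The same holds with the signs exchanged. Adding the two inequalities gives
$$e^+(\nu)+e^-(\nu)\le4\int\nu\log\nu\,dx+\frac4{T_-}\int H\nu\,dx+C .$$
Apply this to the normalised restrictions of $\rho_1^\pm(x,\cdot)$ to large balls. By \eqref{eq:kernel}, \eqref{eq:growth} and the lower semicontinuity of the entropy,
$$e^\pm\big(\rho_1^\pm(x,\cdot)\big)\le CH(x).$$
Finally, \eqref{eq:DV} with $F=\theta H$ and \eqref{eq:decay} give $\theta P^\pm_{1+t}H\le Ce^{-\lambda t}H+C$. For large $t$ this is (B).
\end{proof}

\section{Hypercontractivity and Sharp Rates for the $p$-Entropies}\label{sec:hyper}
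Throughout this section we assume (B). For $1<r<\infty$ and $t\ge1$, H\"older's inequality and \eqref{eq:ratio} give
\begin{equation}\label{eq:pointwise}
|P_tu(x)|\le\norm{u}_r\norm{k_t(x,\cdot)}_{r'}\le C\norm{u}_r\big(P_te^{MH/(r-1)}(x)\big)^{1-1/r}.
\end{equation}
If \eqref{eq:Bprime} holds, Jensen's inequality gives $P_{t_0}e^{\beta H}\le C^{\beta/\theta}e^{\kappa\beta H}$ for $0<\beta\le\theta$. So we may decrease $\theta$, and by iteration
\begin{equation}\label{eq:iterate}
P_{jt_0}e^{\beta H}\le Ce^{\kappa^j\beta H},\qquad0<\beta\le\theta,\ j\ge1 .
\end{equation}

\begin{prop}\label{prop:hyper}
Condition \eqref{eq:Bprime} holds if and only if some $P_t$ is bounded from $L^2(\pi)$ to $L^4(\pi)$. In that case, for any $1<r_1<r_2<\infty$, $P_t$ is bounded from $L^{r_1}(\pi)$ to $L^{r_2}(\pi)$ for large $t$, and statement \textup{(iii)} of Theorem \ref{thm:main} holds.
\end{prop}
\begin{proof}
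Each $P_t$ contracts $L^1(\pi)$ and $L^\infty(\pi)$. By the Riesz-Thorin theorem and iteration, one bound $L^r\to L^{2r}$ with $1<r<\infty$ therefore implies all the bounds $L^{r_1}\to L^{r_2}$ at large times.

Assume \eqref{eq:Bprime}, with $\theta$ so small that $e^{\theta H}\in L^1(\pi)$. Choose $r\ge2$ with $M/(r-1)\le\theta$, and then $t=jt_0\ge1$ with $2\kappa^jM\le\theta$. By \eqref{eq:pointwise} and \eqref{eq:iterate},
$$|P_tu|\le C\norm{u}_re^{\theta H/(2r)} .$$
Thus $P_t:L^r\to L^{2r}$ is bounded. If $u_i\rightharpoonup0$ in $L^r$, then $P_tu_i\to0$ pointwise, and hence in $L^2$ by dominated convergence. So $P_t:L^r\to L^2$ is compact. Composing with a bounded $P_s:L^2\to L^r$ shows that the semigroup is compact on $L^2$ for large times.

We already know that $\norm{P_t-\Pi}_{2\to2}\to0$, and hence $\norm{P_t-\Pi}_{2\to4}\le\frac12$ for large $t$. Following Wang \cite{Wa}, write a real $u$ as $b+g$ with $b=\Pi u$, and put $h=P_tg$. Then $\Pi h=0$ and $4|b||h|^3\le2b^2h^2+2h^4$, so
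$$\norm{P_tu}_4^4\le b^4+8b^2\norm{h}_2^2+3\norm{h}_4^4\le\big(b^2+\norm{g}_2^2\big)^2=\norm{u}_2^4 .$$
This proves (iii).

Conversely, let some $P_t:L^2\to L^4$ be bounded. Choose $\theta$ with $e^{\theta H}\in L^2(\pi)$, and $r$ with $M/r\le\theta/2$ and $M/(r-1)\le1/T_+$. For large $t$ we have $P_te^{\theta H}\in L^r(\pi)$. By \eqref{eq:pointwise} at time $1$ and \eqref{eq:growth},
$$P_{1+t}e^{\theta H}\le Ce^{MH/r}\le Ce^{\theta H/2}.\qedhere$$
\end{proof}

\begin{prop}\label{prop:upper}
If \eqref{eq:Bprime} holds, then $f_\infty\le CH^me^{-H/T_+}$.
\end{prop}
\begin{proof}
Take $\theta<1/T_+$ in \eqref{eq:Bprime} so small that $e^{\theta H}\in L^1(\pi)$. For $s>0$ let
$$\beta_s=\frac{1-s}{T_+}+s\theta,\qquad I(s)=\int e^{\beta_sH}d\pi.$$
Then $I$ is decreasing and $I(1)<\infty$. For $s\le1$, H\"older's inequality, \eqref{eq:growth} and \eqref{eq:Bprime} give
$$P_{t_0}e^{\beta_sH}\le Ce^{(\beta_s-s(1-\kappa)\theta)H}=Ce^{\beta_{(1+c)s}H},$$
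with $c,C$ independent of $s$. By invariance, $I(s)\le CI((1+c)s)$, and so $I(s)\le Cs^{-m}$ for $s\le1$. The choice $s=1/E$ gives $\pi(H\ge E)\le CE^me^{-E/T_+}$ for $E\ge1$. Now apply Proposition \ref{prop:hypo} to $f_\infty$.
\end{proof}

The passage to sharp rates follows the strategy of \cite{AEW}: hypercontractivity moves the solution into $L^2$, where the spectrum determines the decay.

\begin{proof}[Proof of statement \textup{(iv)} under \textup{(B)} and \eqref{eq:Bprime}]
The semigroup $P_t$ is eventually compact. By \cite[Corollary V.3.2]{EN}, the spectrum of $\cL$ consists of eigenvalues of finite algebraic multiplicity, finitely many in each right half-plane. Moreover, $P_t$ is the sum of the corresponding finite-dimensional parts and a remainder that decays faster. As $\norm{P_t-\Pi}_{2\to2}$ decays exponentially, $\mu>0$ and
\begin{equation}\label{eq:sharp}
c(1+t^n)e^{-\mu t}\le\norm{P_t-\Pi}_{2\to2}\le C(1+t^n)e^{-\mu t}.
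\end{equation}
If there is no non-zero eigenvalue, the upper bound holds for every $\mu$.

Let $g=f_0/f_\infty-1$ and $e=e_p(f_0|f_\infty)$. Since $\psi_p(1+g)$ is comparable to $\min(g^2,|g|^p)$, we have $\norm{g}_p^2\le C_p(e+e^{2/p})$ and $e_p(f(t)|f_\infty)\le C_p\norm{P_t^*g}_2^2$. By Proposition \ref{prop:hyper} and duality, some $P_{t_p}^*$ is bounded from $L^p$ to $L^2$. For $t\ge t_p$,
$$\norm{P_t^*g}_2\le C_p\norm{P_{t-t_p}-\Pi}_{2\to2}\norm{g}_p,$$
and \eqref{eq:sharp} gives the estimate. For $t\le t_p$ it follows from the monotonicity of $e_p$.

For optimality, take $f_0=(1+\epsilon g)f_\infty$ with $g$ bounded and $\Pi g=0$. As $\epsilon\to0$, the ratio $e_p(f(t)|f_\infty)/e_p(f_0|f_\infty)$ tends to $\norm{P_t^*g}_2^2/\norm{g}_2^2$. The supremum of this over $g$ is $\norm{P_t-\Pi}_{2\to2}^2$, and we use the lower bound in \eqref{eq:sharp}.
\end{proof}

\section{The Fisher Information}\label{sec:fisher}
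The entropy method derives decay from a logarithmic Sobolev inequality. Here we argue in the opposite direction; see \cite{MW} for related arguments. The next proposition completes the proof of Theorem \ref{thm:general}.

\begin{prop}
Assume \textup{(B)} and \eqref{eq:Bprime}, and let $B-\G\nabla H$ be globally Lipschitz. Then the inequality in Theorem \ref{thm:main}\textup{(v)} holds.
\end{prop}
\begin{proof}
By approximation, it suffices to consider smooth $u=f/f_\infty$, bounded above and away from zero, with bounded gradient. Write $\Ent u=\int u\log u\,d\pi$, and fix $t$ with $\norm{P_t}_{2\to4}=1$.

By Gronwall's lemma, $x_t$ is a Lipschitz function of the Brownian path in Cameron-Martin directions, uniformly in the starting point. Gross' inequality on Wiener space \cite{Gr} then gives
$$P_t(u\log u)-P_tu\log P_tu\le CP_t\big(|\nabla u|^2/u\big).$$
Integrating against $\pi$, we get $\Ent u\le\Ent P_tu+C\int|\nabla u|^2u^{-1}d\pi$.

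It remains to recall how hypercontractivity contracts entropy \cite{AG,Wa,Sa}. Let $v=P_tu$. By duality, $\norm{P_t^*v^{3/4}}_2\le\norm{v^{3/4}}_{4/3}=1$. Jensen's inequality and \eqref{eq:DV} give
$$\Ent v=\int uP_t^*\log v\,d\pi\le\frac23\int u\log\big(P_t^*v^{3/4}\big)^2d\pi\le\frac23\Ent u .$$
Hence $\Ent u\le3C\int|\nabla u|^2u^{-1}d\pi$.
\end{proof}

\section{Networks of Oscillators}\label{sec:networks}
The network \eqref{eq:network} has the form \eqref{eq:FP}, with
$$B=p\cdot\nabla_q-\nabla\Phi\cdot\nabla_p,\qquad\G=\operatorname{diag}(0,\gamma_i),\qquad\D=\operatorname{diag}(0,\gamma_iT_i).$$
The map $p\mapsto-p$ preserves $H$ and exchanges the equation with the reversed one. From (N1), (N2) and the connectedness of the graph we get
\begin{equation}\label{eq:netbounds}
\begin{gathered}
|q|^2\le CH,\qquad q\cdot\nabla\Phi\ge c\Phi-C,\\
|U_i'|+|V_{ij}'|\le CH^{1-1/\ell},\qquad|U_i''|+|V_{ij}''|\le CH^{1-2/\ell}.
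\end{gathered}
\end{equation}
In particular (A) holds.

\begin{lemma}\label{lem:brackets}
Condition \textup{(C)} holds.
\end{lemma}
\begin{proof}
Let $\mathcal M$ be the set of combinations allowed in (C). It is closed under brackets with $B$ and, by the Jacobi identity, with its own elements. It contains $\partial_{p_i}$ for $i\in\cB$. If it contains $\partial_{p_i}$, it contains $\partial_{q_i}=[\partial_{p_i},B]$.

Suppose that $\mathcal M$ contains $\partial_{p_i}$, and $\partial_{p_k}$ for all neighbours $k$ of $i$ except possibly $j$. From $[\partial_{q_i},B]=-\sum_k(\partial_i\partial_k\Phi)\partial_{p_k}$ we get $V_{ij}''\partial_{p_j}\in\mathcal M$. Further brackets with $\partial_{q_i}$ give $V_{ij}^{(r)}\partial_{p_j}\in\mathcal M$ for all $r\ge2$. By (N1), some finite sum $\sum_{r=2}^{r_0}(V_{ij}^{(r)})^2$ is bounded below on $\R$ by a positive constant. Thus $\partial_{p_j}\in\mathcal M$, and (N3) concludes the proof.
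\end{proof}

We turn to \eqref{eq:Bprime}. Estimates of this type go back to Rey-Bellet and Thomas \cite{RT}, and were developed in \cite{Ca,CEHR} for asymptotically homogeneous potentials. We use their high-energy scaling, and give a full proof because our hypotheses differ.

\begin{lemma}\label{lem:window}
For every $\delta>0$ there are $\epsilon,E_0>0$ with the following property. Let $E\ge E_0$, and let $I$ be an interval of length $\Delta=E^{1/\ell-1/2}$. If a path of \eqref{eq:network} satisfies $H\le2E$ and $|w|\le\epsilon\sqrt E$ on $I$, and
$$\int_I\sum_i\gamma_ip_i^2\,dt\le\epsilon E\Delta,$$
then $|p|^2\le\delta E$ on $I$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of counterexamples with $\epsilon\to0$ and $E\to\infty$. Rescale $I$ to $[0,1]$, and put $\hat p=E^{-1/2}p$, $\hat q=E^{-1/\ell}q$. Then $\hat q'=\hat p$ and, uniformly in $s$,
$$\hat p_i(s)-\hat p_i(0)=\int_0^s\big(\hat F_i-\gamma_i\Delta\hat p_i\big)+o(1),\qquad\hat F_i=-E^{1/\ell-1}\partial_i\Phi .$$
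Here $\hat F_i$ is a sum of one pinning force and of one spring force for each neighbour $j$. By \eqref{eq:netbounds} these forces are bounded, and their derivatives in $s$ are bounded by $C|\hat p_i|$ and $C|\hat p_i-\hat p_j|$ respectively.

Along a subsequence, the momenta $\hat p_i$, the differences $\hat q_i-\hat q_j$ along edges, and all the forces converge uniformly. We may also assume that $r\mapsto E^{1/\ell-1}V_{ij}'(E^{1/\ell}r)$ converges locally uniformly, to $\phi_{ij}$ say. By (N1), $\phi_{ij}'(r)\ge c|r|^{\ell-2}$ almost everywhere, so $\phi_{ij}$ is strictly increasing.

Say that a site $i$ is \emph{at rest} if the limit of $\hat p_i$ vanishes on $[0,1]$. The bath sites are at rest. Suppose that $i$ and all its neighbours, except possibly $j$, are at rest. In the limit, $\hat F_i=0$, while the pinning force at $i$ and the spring forces from the resting neighbours are constant. So the force of the spring $ij$ is constant. Since $\phi_{ij}$ is injective, $\hat q_i-\hat q_j$ is constant, and $j$ is at rest. By (N3) all sites are at rest. This contradicts $\sup|\hat p|^2>\delta$.
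\end{proof}

\begin{prop}\label{prop:dissipation}
Conditions \eqref{eq:Bprime} and \textup{(B)} hold.
\end{prop}
\begin{proof}
Start the process at a point of large energy $E$. For $t_0\ge1$ and $\epsilon>0$, to be fixed below, define the events
$$\Omega_1=\Big\{\sup_{[0,t_0]}|w|\le\epsilon\sqrt E,\ \sup_{[0,t_0]}H\le2E\Big\},\qquad\Omega_2=\Big\{\inf_{[0,t_0]}H\ge E/2\Big\}.$$
We claim that $\cD_{t_0}\ge cE$ on $\Omega_1\cap\Omega_2$. The virial identity reads
$$\Big[q\cdot p+\frac12\sum_i\gamma_iq_i^2\Big]_0^{t_0}=\int_0^{t_0}\big(|p|^2-q\cdot\nabla\Phi\big)dt+\sum_i\sqrt{2\gamma_iT_i}\int_0^{t_0}q_i\,dw_i .$$
On $\Omega_1$ the left side is at most $CE$ in absolute value. After an integration by parts, the stochastic integrals are at most $C\epsilon t_0E$ in absolute value. By \eqref{eq:netbounds}, $|p|^2-q\cdot\nabla\Phi\le C|p|^2-cH+C$. So there is $c_1>0$ such that, for $t_0$ large, $\epsilon$ small and $E$ large,
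$$\int_0^{t_0}|p|^2dt\ge c_1t_0E\qquad\text{on }\Omega_1\cap\Omega_2.$$
Fix such a $t_0\ge16/c_1$, and take $\epsilon$ small enough also for Lemma \ref{lem:window} with $\delta=c_1/2$. Divide $[0,t_0]$ into intervals of length $\Delta\le1$ and a shorter remainder. Let $n_1$ be the number of full intervals on which $\sup|p|^2>\delta E$. As $|p|^2\le4E$,
$$c_1t_0E\le4En_1\Delta+\tfrac12c_1t_0E+4E,$$
so $n_1\Delta\ge c_1t_0/16$. Lemma \ref{lem:window} gives $\cD_{t_0}\ge n_1\epsilon E\Delta\ge cE$, as claimed.

Let $\theta=1/(2T_+)$, and split $\E e^{\theta H(x_{t_0})}$ into three parts.
\begin{itemize}
\item On $\Omega_1\cap\Omega_2$, Lemma \ref{lem:growth} and the claim give the bound $Ce^{\theta E-c\theta E/2}$.
\item On $\Omega_2^c$, the strong Markov property and \eqref{eq:growth} give $Ce^{\theta E/2}$.
\item The event $\Omega_1^c$ has probability at most $Ce^{-cE}$, by Gaussian tails and the maximal inequality for the supermartingale of Lemma \ref{lem:growth}. The Cauchy-Schwarz inequality and \eqref{eq:growth} with $\beta=2\theta$ give $Ce^{\theta E-cE/2}$.
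\end{itemize}
Bounded energies are covered by \eqref{eq:growth}. This proves \eqref{eq:Bprime}. Jensen's inequality and the symmetry $p\mapsto-p$ then give (B).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Theorem \ref{thm:general}, Lemma \ref{lem:brackets} and Proposition \ref{prop:dissipation}. If $\ell=2$, the drift is globally Lipschitz by \eqref{eq:netbounds}.
\end{proof}

We end with the case of strong pinning, where energy can remain trapped at a single site. This mechanism was studied by Hairer and Mattingly \cite{HM09}.

\begin{prop}\label{prop:negative}
Assume \textup{(N1)} and \textup{(N3)}, and let some site lie outside $\cB$. Suppose that every $U_i''(r)$ is comparable to $|r|^{\ell'-2}$ for large $|r|$, with $\ell'>2(\ell-1)$. Then, whatever the temperatures, no steady state satisfies \eqref{eq:decay}.
\end{prop}
\begin{proof}
Conditions (A) and (C) hold as before. Let $i\notin\cB$ and $H_i=\frac12p_i^2+U_i(q_i)$. Since $|q|\le CH^{1/\ell'}$, we have
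$$\Big|\frac{d}{dt}H_i\Big|\le CH^\alpha,\qquad\alpha=\frac12+\frac{\ell-1}{\ell'}<1.$$
By \eqref{eq:growth} and Jensen's inequality, $P_tH\ge P_tH_i\ge H_i-Ct(H+C_0t)^\alpha$. Let $p_i\to\infty$ with all other coordinates equal to zero. Then $\liminf P_tH/H\ge1$ for every $t$, so (B) fails. Theorem \ref{thm:general}(a) and the symmetry $p\mapsto-p$ give the result.
\end{proof}

For harmonic springs ($\ell=2$), a common pinning exponent $\ell'\ge2$ and at least one site without a bath, the Boltzmann entropy therefore decays exponentially if and only if $\ell'=2$. For $\ell>2$ we leave the range $\ell<\ell'\le2(\ell-1)$ open.

\begin{thebibliography}{99}

\bibitem{AS} A. Agrachev, Yu. Sachkov, \textit{Control Theory from the Geometric Viewpoint}, Springer (2004).

\bibitem{AG} R. Ahlswede, P. G\'acs, \textit{Spreading of sets in product spaces and hypercontraction of the Markov operator}, Ann. Probab. \textbf{4} (1976), 925--939.

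\bibitem{AEW} A. Arnold, A. Einav, T. W\"ohrer, \textit{On the rates of decay to equilibrium in degenerate and defective Fokker-Planck equations}, arXiv:1709.10216.

\bibitem{AE} A. Arnold, J. Erb, \textit{Sharp entropy decay for hypocoercive and non-symmetric Fokker-Planck equations with linear drift}, arXiv:1409.5425.

\bibitem{AMTU} A. Arnold, P. Markowich, G. Toscani, A. Unterreiter, \textit{On convex Sobolev inequalities and the rate of convergence to equilibrium for Fokker-Planck type equations}, Comm. Partial Differential Equations \textbf{26} (2001), 43--100.

\bibitem{BV} F. Bolley, C. Villani, \textit{Weighted Csisz\'ar-Kullback-Pinsker inequalities and applications to transportation inequalities}, Ann. Fac. Sci. Toulouse Math. \textbf{14} (2005), 331--352.

\bibitem{Ca} P. Carmona, \textit{Existence and uniqueness of an invariant measure for a chain of oscillators in contact with two heat baths}, Stoch. Proc. Appl. \textbf{117} (2007), 1076--1092.

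\bibitem{CEHR} N. Cuneo, J.-P. Eckmann, M. Hairer, L. Rey-Bellet, \textit{Non-equilibrium steady states for networks of oscillators}, Electron. J. Probab. \textbf{23} (2018), no. 55.

\bibitem{EH} J.-P. Eckmann, M. Hairer, \textit{Spectral properties of hypoelliptic operators}, Comm. Math. Phys. \textbf{235} (2003), 233--253.

\bibitem{EPR} J.-P. Eckmann, C.-A. Pillet, L. Rey-Bellet, \textit{Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures}, Comm. Math. Phys. \textbf{201} (1999), 657--697.

\bibitem{EN} K.-J. Engel, R. Nagel, \textit{One-Parameter Semigroups for Linear Evolution Equations}, Springer (2000).

\bibitem{Fl} W. H. Fleming, \textit{Exit probabilities and optimal stochastic control}, Appl. Math. Optim. \textbf{4} (1978), 329--346.

\bibitem{Gr} L. Gross, \textit{Logarithmic Sobolev inequalities}, Amer. J. Math. \textbf{97} (1975), 1061--1083.

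\bibitem{HM09} M. Hairer, J. C. Mattingly, \textit{Slow energy dissipation in anharmonic oscillator chains}, Comm. Pure Appl. Math. \textbf{62} (2009), 999--1032.

\bibitem{HM11} M. Hairer, J. C. Mattingly, \textit{Yet another look at Harris' ergodic theorem for Markov chains}, in: Seminar on Stochastic Analysis, Random Fields and Applications VI, Birkh\"auser (2011), 109--117.

\bibitem{Ho} L. H\"ormander, \textit{Hypoelliptic second order differential equations}, Acta Math. \textbf{119} (1967), 147--171.

\bibitem{IK} K. Ichihara, H. Kunita, \textit{A classification of the second order degenerate elliptic operators and its probabilistic characterization}, Z. Wahrsch. Verw. Gebiete \textbf{30} (1974), 235--254.

\bibitem{Ko} J. J. Kohn, \textit{Pseudo-differential operators and hypoellipticity}, Proc. Sympos. Pure Math. \textbf{23} (1973), 61--69.

\bibitem{LL1} B. Li, J. Lu, \textit{Space-time log-Sobolev inequality and hypocoercive hypercontractivity for underdamped Langevin dynamics}, arXiv:2605.25083.

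\bibitem{LL2} B. Li, J. Lu, \textit{Space-time HWI inequalities and the Wasserstein current for kinetic equations}, arXiv:2611.04831.

\bibitem{Lu} J. Lu, \textit{A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics}, arXiv:2605.01933.

\bibitem{MN} C. Maes, K. Neto\v{c}n\'y, \textit{Rigorous meaning of McLennan ensembles}, J. Math. Phys. \textbf{51} (2010), 015219.

\bibitem{Me} A. Menegaki, \textit{Quantitative rates of convergence to non-equilibrium steady state for a weakly anharmonic chain of oscillators}, J. Stat. Phys. \textbf{181} (2020), 53--94.

\bibitem{Mo} P. Monmarch\'e, \textit{Generalized $\Gamma$ calculus and application to interacting particles on a graph}, arXiv:1510.05936.

\bibitem{MW} P. Monmarch\'e, S. Wang, \textit{Logarithmic Sobolev inequalities for non-equilibrium steady states}, Potential Anal. (2025).

\bibitem{RT} L. Rey-Bellet, L. E. Thomas, \textit{Exponential convergence to non-equilibrium stationary states in classical statistical mechanics}, Comm. Math. Phys. \textbf{225} (2002), 305--329.

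\bibitem{Sa} J. Salez, \textit{Hyper-contractivity and entropy decay in discrete time}, arXiv:2602.17305.

\bibitem{SV} D. W. Stroock, S. R. S. Varadhan, \textit{On the support of diffusion processes with applications to the strong maximum principle}, Proc. Sixth Berkeley Symp. Math. Statist. Probab., Vol. III (1972), 333--359.

\bibitem{Vi} C. Villani, \textit{Hypocoercivity}, Mem. Amer. Math. Soc. \textbf{202} (2009), no. 950.

\bibitem{Wa} F.-Y. Wang, \textit{Hypercontractivity and applications for stochastic Hamiltonian systems}, J. Funct. Anal. \textbf{272} (2017), 5360--5383.

\end{thebibliography}
\end{document}
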